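\documentclass[10pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\title{Projective Calabi--Yau threefolds in characteristics 71 and 89\\ non-liftable to characteristic 0}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For $p=71$ and $p=89$ we construct a smooth projective Calabi--Yau threefold over $\overline{\F}_p$ with vanishing third Betti number. It lifts neither to characteristic zero nor to the Witt vectors of length two, it is rigid, and it has no crystalline torsion. The threefolds are minimal models of dihedral quotients of pencils of supersingular K3 surfaces. Their projectivity depends on the roots of two explicit lattices, of ranks $16$ and $17$.
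\end{abstract}
\maketitle

\section{Introduction}

A Calabi--Yau threefold with $b_3=0$ cannot be lifted to characteristic zero. Projective examples were found by Hirokado \cite{Hi} in characteristic three and by Schr\"oer \cite{Schr} in characteristics two and three. Recently Burek, Chmiel, Cynk and Oczko \cite{BCCO} found one in characteristic five, answering a question of Schoen \cite{Scho}. The examples in large characteristic in \cite{CvS,CSch} are non-projective algebraic spaces.

We show that the phenomena of \cite[Theorem~1.1]{BCCO} occur on projective threefolds in much larger characteristic.

\begin{theorem}\label{thm:main}
Let $p\in\{71,89\}$ and $k=\overline{\F}_p$. There is a smooth projective Calabi--Yau threefold $X=X_p$ over $k$ with
\[
b_3(X)=0,\qquad b_2(X_{71})=8,\qquad b_2(X_{89})=7.
\]
It has no smooth proper lifting to characteristic zero, ramified or not, and no lifting to $W_2(k)$. Moreover
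\[
H^1(X,T_X)=0,\qquad H^3_{\mathrm{dR}}(X/k)=0,
\]
the crystalline cohomology of $X$ is torsion-free, Frobenius is zero on $H^3(X,\cO_X)$, and the versal deformation ring of $X$ over $W(k)$ is $k$.
\end{theorem}

Like Schr\"oer \cite{Schr} and Ekedahl \cite{Ek}, we start from a smooth pencil of supersingular K3 surfaces, and like Ekedahl we describe it by the periods of Ogus. Such pencils are also studied in \cite{BL}. The Hodge bundle of the pencil has degree $p-1$, whereas a Calabi--Yau total space requires degree two. For $p=3n-1$ we lower the degree by dividing by a dihedral group of order $2n$. The resulting fibration has three singular fibers. One is a nodal K3 surface, one contains a double rational surface, and one has a singularity of type $Q_{10}$ or $Z_{11}$. The Hodge degree becomes
\[
\frac{p-1}{2n}+0+\frac12+\frac1n=2 .
\]

The difficulty is projectivity. Every $(-2)$-curve in a fiber which is orthogonal to the invariant divisor classes must be contracted before the quotient is taken. Apart from the curves which give the nodal fiber, any such curve would leave a singular point on the threefold. We find a group action with no unwanted curves by embedding a cyclotomic lattice by means of a eutactic star, a device taken from Conway and Sloane \cite{CS}. The study of the third fiber is modeled on the relation between triangle singularities and K3 surfaces in characteristic zero; see \cite{Lo}.

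Section~2 recalls the pencil, and Section~3 constructs the group action. Sections~4 and~5 treat the singular fibers. Sections~6 and~7 prove Theorem~\ref{thm:main}. The lattices are special to the two primes. We do not decide whether projective examples exist in all characteristics, or in infinitely many.

\medskip\noindent\textbf{Notation and conventions.}
Calabi--Yau means $\omega_X\simeq\cO_X$ and $H^1(\cO_X)=H^2(\cO_X)=0$. Betti numbers are $\ell$-adic. A root is a vector of square $-2$, or of square $2$ in a positive definite lattice. Throughout,
\[
(p,n,d,a)=(71,24,3,11)\quad\text{or}\quad(89,30,2,12),
\]
and $G=\langle g,\tau\mid g^n=\tau^2=(g\tau)^2=1\rangle$. We put $\tau'=g\tau$.

\section{Preliminaries}

Let $N$ be an even lattice of signature $(1,21)$ with $V=N^*/N\simeq\F_p^4$. The quadratic form on $V$ is non-split. Let $P\simeq\mathbb P^1_k$ be one of the two families of isotropic planes in $V\otimes k$, with tautological bundle $\mathcal K\simeq\cO(-1)^2$. For $x\in P$ let $N_x\subset N^*$ be the preimage of $\mathcal K_x\cap V$. Then $N_x/N$ is zero or an isotropic line, and each isotropic line of $V$ occurs for exactly one $x$.

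We use the crystalline Torelli theorem of Ogus \cite{Og79,Og83} in the following form; see also \cite{Li}.

\begin{theorem}[Ogus]\label{thm:ogus}
Let $P^\circ\subset P$ be open. Let $h\in N$ have positive square and be orthogonal to no root of any $N_x$ with $x\in P^\circ$. There is a smooth family of $N$-marked K3 surfaces $\cY\to P^\circ$ whose period map is the inclusion and on which $h$ is relatively ample. It is unique up to a unique isomorphism. It is a universal deformation of each marked fiber, and $\Pic\cY_x=N_x$. Under $V\simeq pN^*/pN$, the kernel of $c_1\colon N\otimes\cO\to\mathcal H^2_{\mathrm{dR}}$ is the Frobenius pullback $\mathrm{Fr}^*\mathcal K$.
\end{theorem}

\begin{lemma}\label{lem:pencil}
Let $\omega$ be the Hodge line bundle of $\cY$.
\begin{enumerate}
\item No class in $N_x\setminus N$ extends to first order. An automorphism of the family which fixes $x$, preserves $N$ and is trivial on $N_x/N\ne0$ acts by the same character on $\omega_x$ and on $T_x^*P$.
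\item If $P^\circ=P$, then $\deg\omega=p-1$, the crystalline cohomology of $\cY$ is torsion-free, and $H^1(\cO_\cY)=H^0(\Omega^1_\cY)=H^0(\Omega^2_\cY)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image $\mathcal B$ of $c_1$ has rank $20$. Its orthogonal complement is $\mathcal A=(V\otimes\cO)/\mathrm{Fr}^*\mathcal K\simeq\mathrm{Fr}^*(\cO(1)^2)$, and $\omega\subset\mathcal A\subset\mathcal B$. By universality the Kodaira--Spencer map gives
\begin{equation}\label{eq:ks}
T_P\simeq\mathcal Hom(\omega,\mathcal A/\omega).
\end{equation}
A class in $N_x$ is orthogonal to $\omega_x$, and it is orthogonal to $\mathcal A_x$ exactly when it lies in $N$. So $(\mathcal A/\omega)_x$ is dual to $(N_x/N)\otimes k$ when the latter is nonzero. This proves (1).

Taking degrees in \eqref{eq:ks} gives $2=2p-2\deg\omega$. The graded pieces of $\mathcal A\subset\mathcal B\subset\mathcal H^2_{\mathrm{dR}}$ are $\mathrm{Fr}^*\mathcal E$ with the canonical connection, for $\mathcal E=\cO(1)^2$, $\cO^{18}$, $\cO(-1)^2$. In each case $H^1(\mathcal E)=H^0(\mathcal E\otimes\Omega^1_P)=0$. By the Cartier isomorphism and the Leray spectral sequence, $\cY$ has no odd de Rham cohomology, and hence no crystalline torsion. The vanishing of $H^0(\Omega^2)$ follows from \eqref{eq:ks}. The other two vanishings hold for every smooth K3 pencil.
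\end{proof}

\section{The dihedral action on the lattice}

\begin{proposition}\label{prop:lattice}
There is a lattice $N$ as in Section~2 with an action of $G$ such that $M=N^G$ contains a vector of positive square and the following hold.
\begin{enumerate}
\item $G$ embeds in $\mathrm{SO}(V)$ and fixes a nonzero vector. The fixed spaces $V^g$ and $V^{\tau'}$ are split planes.
\item $\tau$ is the product of the reflections in orthogonal roots $r_1,\dots,r_a\in N^*\setminus N$, whose classes span a line of $V$. Every root of $N^*$ orthogonal to $M$ is $G$-conjugate to some $\pm r_i$.
\item The orthogonal complement of $N^g$ in $N$ has rank $13-d$ and discriminant $dp^2$. If $y\in N$ is orthogonal to $M$, its projection to $N^g\otimes\Q$ is zero or has square less than $-2/3$.
\item The $(-1)$-eigenlattice of $\tau'$ has rank $11$, and the $2$-part of its discriminant is $2^{11}$.
\end{enumerate}
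\end{proposition}

Until Section~\ref{ss:glue} all lattices are positive definite, and $Q(u)=u^2/2$.

\subsection{A cyclotomic lattice}
Let $\varepsilon$ be a primitive cube root of unity. Let $\zeta=e^{2\pi i/24}$ if $p=71$, and $\zeta=e^{2\pi i/15}$ if $p=89$. Put $c_j=\zeta^j+\zeta^{-j}$, $F=\Q(c_1)$ and $\theta=1+c_1$. The quartic field $F$ has discriminant $2304$, respectively $1125$, and $\Q(\zeta)/F$ is unramified at all finite primes. The map $\zeta\mapsto\varepsilon$ identifies $\Z[\zeta]/\theta$ with $\Z[\varepsilon]/2$, respectively $\Z[\varepsilon]/5$.

We fix an element $\kappa\in F$ and a basis $(e_i)$ of $\cO_F$, and put $\Gamma=(\Tr\kappa e_ie_j)$:
\[
\begin{array}{c|c|c}
&p=71&p=89\\\hline
\kappa&(108+9\sqrt2+14\sqrt3+13\sqrt6)/24&(46c_1+73c_2+65c_4+80c_7)/3\\[2pt]
(e_i)&1,\ (\sqrt6-\sqrt2)/2,\ \sqrt2,\ \sqrt3&1,\ c_6,\ c_7-1,\ c_1-c_7+1\\[2pt]
\Gamma&\begin{pmatrix}18&5&3&7\\5&29&-11&-2\\3&-11&36&13\\7&-2&13&54\end{pmatrix}&
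\begin{pmatrix}88&-9&-31&-12\\-9&97&-12&-19\\-31&-12&107&-16\\-12&-19&-16&123\end{pmatrix}\\
\det\Gamma&2\cdot71^3&445^3\\
\Nm\kappa&71^3/1152&89^3/9
\end{array}
\]
The matrix $\Gamma$ is positive definite, so $\kappa$ is totally positive. It has rank one modulo $71$, respectively modulo $445$. Hence, for the same modulus,
\begin{equation}\label{eq:rho}
\Tr(\kappa y)\equiv\Tr(\kappa)\rho(y)\qquad(y\in\cO_F)
\end{equation}
for a ring homomorphism $\rho$. For $p=71$ it sends $\sqrt2,\sqrt3,\sqrt6$ to $12,28,52$. For $p=89$ it sends $\sqrt5$, $c_1-c_4$, $c_2-c_7$ to $70,95,35$.

Put $q(x)=\Tr_{F/\Q}(\kappa x\bar x)$. For $p=71$ define
\[
L^*=\{(x,z)\in\theta^{-1}\Z[\zeta]\times\Z[\varepsilon]:\ \theta x\equiv z \bmod\theta\},\qquad
Q=\frac{q(x)}{71}+\frac{|z|^2}{6},\qquad g=(\zeta,\varepsilon).
\]
For $p=89$ define
\begin{gather*}
L^*=\{(x,z,m)\in\Z[\zeta]\times\Z[\varepsilon]\times\Z:\ 3x\equiv z\bmod\theta,\ \ z\equiv m\bmod(1-\varepsilon)\},\\
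Q=\frac{q(x)}{445}+\frac{|z|^2}{15}+\frac{m^2}{12},\qquad g=-(\zeta,\varepsilon,1).
\end{gather*}
In both cases $g$ acts by multiplication, and $\tau$ acts as minus complex conjugation.

The congruences make $Q$ integral at $2$ for $p=71$, and at $3$ and $5$ for $p=89$. The bilinear form of $q$ on $\Z[\zeta]$ has discriminant $(\det\Gamma)^2$, so $L^*$ has discriminant $1/(dp^2)$. Thus the dual $L$ of $L^*$ is an even lattice of rank $13-d$, and
\[
L^*/L=V_1\oplus\Z/d,\qquad V_1\simeq\Z[\zeta]/\mathfrak p\simeq\F_{p^2},
\]
where $\mathfrak p$ is the prime over $p$ defined by $\rho$. The plane $V_1$ is anisotropic. The element $g$ acts on it with order $n$, and acts trivially on $\Z/d$.

\subsection{A eutactic star}
Let $R\subset L^*$ be the sublattice of real vectors, that is, the $(-1)$-eigenlattice of $\tau$. Write the first component in the basis $(e_i)$. The following vectors $u_1,\dots,u_a$ generate $R$. For $p=71$:
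\begin{gather*}
u_{1},u_2=(\tfrac12,0,\tfrac12,-\tfrac12;\pm1),\qquad
u_{3},u_4=(\tfrac12,0,-\tfrac12,\tfrac12;\pm1),\qquad
u_{5},u_6=(\tfrac12,0,-\tfrac12,-\tfrac12;\pm1),\\
u_7=u_8=(1,0,0,0;0),\quad u_9=(0,1,0,0;0),\quad u_{10}=(1,-1,0,0;0),\quad u_{11}=(0,1,1,0;0).
\end{gather*}
For $p=89$:
\begin{gather*}
u_1=u_2=(0,1,0,0;1,1),\qquad u_3=(0,0,-1,0;1,1),\qquad u_4=(-1,-1,0,0;1,1),\\
u_5=(0,-1,0,-1;1,1),\quad u_6=(1,0,0,1;1,1),\quad u_7=(1,0,0,0;-2,1),\quad u_8=(-1,0,-1,0;-2,1),\\
u_9=(0,0,-1,0;1,-2),\quad u_{10}=(0,1,1,0;0,0),\quad u_{11}=(1,0,1,1;0,0),\quad u_{12}=(1,0,0,-1;0,0).
\end{gather*}
The matrix $\sum u_i^{\mathsf T}u_i$ is, in the two cases,
\[
\frac12\begin{pmatrix}9&-2&-1&-1\\-2&6&2&0\\-1&2&5&-1\\-1&0&-1&3\end{pmatrix}\oplus(6),
\qquad
\begin{pmatrix}6&1&2&1\\1&5&1&1\\2&1&5&1\\1&1&1&4\end{pmatrix}\oplus(15)\oplus(12).
\]
This is the inverse of the matrix of $Q$ on $R_\Q$. Equivalently, $\sum(u_i\cdot y)^2=2y^2$ for $y\in R_\Q$. In a basis of $R$ the determinant of $\sum u_i^{\mathsf T}u_i$ is $\Delta=213$, respectively $\Delta=356$.

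Give $\Q^a$ an orthogonal basis of roots $r_i$, and embed $R_\Q$ isometrically by $y\mapsto\frac12\sum(u_i\cdot y)r_i$. Then $r_i=u_i+w_i$ with $w_i\perp R$. The lattice $C=\sum\Z w_i$ has rank six. Inside $L_\Q\oplus C_\Q$ form the even lattice
\[
\Lambda_1=L+\sum\Z r_i .
\]
Let $g$ act on $C$ as $1$ and $\tau$ as $-1$. Then $\tau$ is the product of the reflections in the $r_i$.

We have $R_\Q\cap\sum\Z r_i=2R^*=(1-\tau)L$. Hence $L$ is primitive in $\Lambda_1$, and $\det C=2^6/\Delta$. Consequently
\[
\det\Lambda_1=\det L\cdot\det C=2^{d+3}p .
\]
Under the projection $\Lambda_1\to L^*\to V_1$ the $r_i$ map to nonzero elements of one line. Let $\Lambda$ be the kernel. It has rank $19-d$ and discriminant $2^{d+3}p^3$. It is stable under $G$, because $g$ is trivial on $\Z/d$. For the same reason $g$ is trivial on the $2$-part of $\Lambda^*/\Lambda$. So is $\tau$, being a product of reflections in roots of $\Lambda_1$. The $p$-part of $\Lambda^*/\Lambda$ is $V_1\oplus V_0$, where the line $V_0$ comes from $C$. Let $\Lambda^\sharp\subset L^*\oplus C$ be its preimage in $\Lambda^*$.

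The $(-1)$-eigenplane of $\tau$ in $V_1\oplus V_0$ contains the isotropic class of $r_1$, so it is split. The rotation $g$ has order $(p+1)/3$, so it is not a square in $\mathrm{SO}(V_1)\simeq\Z/(p+1)$. Thus the lines of $V_1$ negated by $\tau$ and by $\tau'$ have different discriminants. It follows that
\begin{equation}\label{eq:aniso}
\text{the $(-1)$-eigenplane of $\tau'$ in $V_1\oplus V_0$ is anisotropic.}
\end{equation}

\begin{lemma}\label{lem:short}
For $p=71$, the nonzero values of $213\,Q$ on $C$ up to $123$ are $84,92,102,110,122$. For $p=89$, the nonzero values of $356\,Q$ on $C$ up to $195$ are $125,128,153,157,161,168,169,188$.
\end{lemma}

\begin{proof}
Use $w_i\cdot w_j=2\delta_{ij}-u_i\cdot u_j$. In the bases $(w_5,w_6,w_1,w_2,w_{10},w_7)$ and $(w_7,w_8,w_4,w_6,w_1,w_2)$, the matrices of $\Delta Q$ are
\[
\left(\begin{smallmatrix}
92&-50&-52&19&15&-12\\-50&92&19&-52&15&-12\\-52&19&122&-20&-27&-21\\
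19&-52&-20&122&-27&-21\\15&15&-27&-27&102&-39\\-12&-12&-21&-21&-39&159
\end{smallmatrix}\right),\qquad
\left(\begin{smallmatrix}
161&-79&81&-43&25&25\\-79&125&-11&41&1&1\\81&-11&169&-15&17&17\\
-43&41&-15&153&-31&-31\\25&1&17&-31&225&-131\\25&1&17&-31&-131&225
\end{smallmatrix}\right).
\]
Their inverses have diagonal entries at most $5/\Delta$. So a vector in the stated range has coordinates in $\{0,\pm1\}$, and we evaluate the forms on these vectors. Up to sign, the vectors in the range are $w_1,\dots,w_6,w_{10},w_{11}$ for $p=71$, and $w_4,\dots,w_9,w_{12},w_1+w_2$ for $p=89$.
\end{proof}

\subsection{The roots}

\begin{lemma}\label{lem:roots}
Every root of $\Lambda^\sharp$ is $G$-conjugate to some $\pm r_i$.
\end{lemma}

\begin{proof}
Write the root as $u+w$ with $u\in L^*$ and $w\in C$, so that $Q(u)+Q(w)=1$. Let $x$ be the first component of $u$. Put $\nu=\kappa x\bar x$, $q=\Tr\nu$ and $T_j=\Tr(\nu\sqrt j)$ for $\sqrt j\in F$. The inequality of arithmetic and geometric means, applied over $\Q(\sqrt j)$, gives
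\begin{equation}\label{eq:amgm}
q^2-T_j^2/j\ \ge\ 16\sqrt{\Nm\kappa\cdot\Nm x},
\end{equation}
where $\Nm x$ is the norm from $\Q(\zeta)$. In particular, if $u$ has trivial class in $V_1$ then $x=0$, since otherwise $\mathfrak p\mid x$ would force $Q(u)>1$.

If $w=0$, the class of $u$ in $V_1$ is isotropic, hence trivial. Then $x=0$, and no vector of $L^*$ with $x=0$ has $Q=1$. Therefore $w\ne0$. Lemma~\ref{lem:short} now gives $Q(u)\le43/71$, respectively $Q(u)\le231/356$. In this range $x=0$ implies $u=0$.

\smallskip\noindent\emph{Step 1: the ideal $(x)$ is stable under conjugation.}
Suppose not. A non-stable integral ideal has norm at least $9$ for $p=71$, and at least $16$ for $p=89$.

Let $p=71$. The right side of \eqref{eq:amgm} exceeds $846$ if $x\in\Z[\zeta]$, and $423$ otherwise. Hence $z=0$ and $q\ge30$ in the first case, while $|z|=1$ and $q\ge43/2$ in the second. Lemma~\ref{lem:short} leaves $q\in\{37,43\}$ in the first case and $q\in\{45/2,57/2\}$ in the second. By \eqref{eq:rho},
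\[
(T_2,T_3,T_6)\equiv(12,28,52)\,q\pmod{71}.
\]
At $2$ the trace dual of $\kappa\cO_F$ is $\theta^{-1}\cO_F=\cO_F+\Z\frac{1+\sqrt2+\sqrt3}2$. So in the first case $T_2+T_6$ and $q+T_2+T_3$ are even. In the second case $T_2,T_6$ are integers of opposite parity and $T_3\in\frac12+\Z$.

For $q=45/2$ we get $|T_3|\ge53/2$. For $q=57/2,\,37,\,43$, inequality \eqref{eq:amgm} forces $T_2=-13,\,18,\,19$. The parity conditions then give $|T_6|\ge62$, $|T_6|\ge64$ and $|T_3|\ge68$, respectively. Each of these four bounds contradicts \eqref{eq:amgm}.

Let $p=89$. The right side of \eqref{eq:amgm} exceeds $17911$, so $q\ge134$. We have $1780\,Q(u)=4q+89\mu\le1155$, where $\mu=(4|z|^2+5m^2)/3\in\{0,3,4,7,8,11,\dots\}$. If $\mu=0$, then $\theta\mid x$, so $\Nm x\ge400$ and $q\ge300$, which is too large. Hence $\mu=3$ or $4$, and $356\,Q(w)\le195$. Lemma~\ref{lem:short} leaves seven values of $q$. Since $T_5\equiv70q\pmod{445}$ and $T_5\equiv q\pmod2$, we obtain
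\[
\begin{array}{c|ccccccc}
q&146&167&177&182&187&196&222\\\hline
|T_5|\ge&430&325&375&280&185&370&410 .
\end{array}
\]
This contradicts \eqref{eq:amgm} unless $q=187$ and $T_5=185$. In that case put $T'=\Tr\nu(c_1-c_4)$ and $T''=\Tr\nu(c_2-c_7)$. Their parities are those of $(q+T_5)/2$ and $(q-T_5)/2$. Together with \eqref{eq:rho} this gives $T'\equiv410$ and $T''\equiv315\pmod{890}$. Then
\[
2238<2\sqrt{\Nm\nu}\le\Tr_{\Q(\sqrt5)/\Q}\Nm_{F/\Q(\sqrt5)}\nu
=\frac{q^2}8+\frac{T_5^2}{40}-\frac{T'^2+T''^2}{60}<772,
\]
which is absurd.

\smallskip\noindent\emph{Step 2: reduction to $\Q^a$.}
If $x\ne0$, then $\bar x/x$ is a root of unity by Step~1 and Kronecker's theorem. So some reflection $g^j\tau$ negates $x$. It therefore negates $z$ modulo $2$, respectively $5$. The bound on $Q(u)$ and \eqref{eq:amgm} give $|z|\le1$ for $p=71$, and $|z|,|m|\le2$ for $p=89$. Hence the reflection negates $z$. For $p=89$ it then negates $m$, by the congruence modulo $1-\varepsilon$. So it negates $u+w$.

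If this reflection were conjugate to $\tau'$, the class of the root would vanish by \eqref{eq:aniso}, forcing $x=0$. Thus, after conjugation, the root is negated by $\tau$, that is, it lies in $\Q^a$. This also holds when $u=0$. The element $g^{n/2}$ interchanges the two isotropic lines negated by $\tau$. So we may assume that the root lies in
\[
\Lambda_1\cap\Q^a=\sum\Z r_i+(L\cap R).
\]

For $y\in L\cap R$, pairing with $y$ is even on $(1-\tau)L^*$. Since $\Q(\zeta)/F$ and $\Q(\varepsilon)/\Q$ are unramified at $2$, this sublattice is $R$ for $p=71$, and is defined in $R$ by $2\mid m$ for $p=89$. Hence a vector of $\Lambda_1\cap\Q^a$ has either no or exactly eight coordinates in $\frac12+\Z$. In the latter case its square is at least $4$. So the root is one of the $\pm r_i$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lattice}}\label{ss:glue}
Let $\phi_2\oplus\phi_p$ be the discriminant form of $\Lambda$. Choose a form $\psi$ on $\Z/p$ such that $(-\phi_p)\oplus\psi$ is non-split, and so has signature $4$ modulo $8$. Then $\phi_2\oplus\psi$ has signature $(19-d)+4\equiv1-(d+2)$, and its length is at most $d+3$.

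There is a relation $u_7-u_9-u_{10}=0$, respectively $u_1-u_3-u_{10}=0$. Half of the corresponding combination of the $r_i$ lies in $\Lambda^*$ and has square $3/2$. So $\phi_2$ has an orthogonal summand of order two. These conditions guarantee an even lattice $M$ of signature $(1,d+2)$ with discriminant form $\phi_2\oplus\psi$, by \cite[Theorem~1.10.1]{Ni}.

Glue $M$ to $\Lambda(-1)$ along the $2$-parts, and call the result $N$. The action of $G$ extends by the identity on $M$. Now (1) follows from \eqref{eq:aniso}, because the complement of an anisotropic plane in $V$ is split. Assertion (2) is Lemma~\ref{lem:roots}. Assertion (3) holds because $Q>1/3$ on $C\setminus0$.

For (4), a vector of $L^*$ negated by $\tau'$ lies in $L\otimes\Z_2$; for $p=89$ this is because $m=0$. So at $2$ the eigenlattice is the sum of $L^{\tau'=-1}$ and $\Lambda\cap C_\Q$. The first has rank five. At $2$ it is the fixed lattice of a conjugation on a unimodular Hermitian lattice for an unramified extension, so it contributes $2^5$. The sum $L\oplus(\Lambda\cap C_\Q)$ has index $dp$ in $\Lambda_1$. So the second has discriminant $d\det\Lambda_1$, and contributes $2^6$.\qed

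\section{The dihedral quotient}

The group $G$ acts faithfully on $P$. The map $P\to B=P/G$ has three branch points, with inertia groups generated by $\tau$, $\tau'$ and $g$. The fixed points of $g$ and $\tau'$ correspond to the isotropic lines of $V^g$ and $V^{\tau'}$. The line spanned by the $r_i$ gives a fixed point $x_\tau$ of $\tau$.

Choose a general $h\in M$ of positive square. Precisely, we require that every vector of $N^*$ of square at least $-6$ which is orthogonal to $h$ be orthogonal to $M$. Apply Theorem~\ref{thm:ogus} to a general class close to $h$. This gives a smooth projective family $\cY\to P$ on which $h$ is relatively nef. Let $\cY\to Z$ be the contraction defined by $h$. By Proposition~\ref{prop:lattice}(2), it contracts exactly $a$ disjoint $(-2)$-curves in each fiber over $Gx_\tau$.

By the uniqueness in Theorem~\ref{thm:ogus}, $G$ acts on $\cY$ away from these fibers. The fibers are not ruled, so the resulting birational maps of $\cY$ are isomorphisms in codimension one \cite{MM}. They preserve $h$, and therefore $G$ acts regularly on $Z$. The quotient $Z/G$ is projective over $B$, and smooth away from the three branch points.

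At a fixed point we write $\lambda$ for a local parameter which is an eigenvector of the inertia group, and $\sigma$ for a local generator of $\omega$ which is also an eigenvector.

\begin{lemma}\label{lem:tau}
Over the image of $x_\tau$ the threefold $Z/G$ is smooth. The fiber is a K3 surface with $a$ nodes, and $\sigma$ generates the relative canonical sheaf.
\end{lemma}

\begin{proof}
The isometry $\tau$ reverses the signs of all the $r_i$. So it identifies $\cY$, near $x_\tau$, with its flop in the $a$ curves. The flop has the same special fiber, with the marking composed with the reflections in the $r_i$. Their product is $\tau$. Hence the induced automorphism of $\cY_{x_\tau}$ preserves the marking, and is the identity.

Thus $\tau$ is trivial on $Z_{x_\tau}$, and $Z$ is locally the base change of $Z/\tau$ by $t=\lambda^2$. At a node of the fiber, $Z/\tau$ has a formal equation $xy+z^2=t^j$. If $j>1$, the exceptional curve extends to first order in $\lambda$. This is excluded by Lemma~\ref{lem:pencil}(1). So $j=1$.
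\end{proof}

\begin{lemma}\label{lem:tauprime}
Over the image of a fixed point of $\tau'$, the threefold $Z/G$ has transversal $A_1$-singularities along one smooth rational curve. After blowing up this curve, the fiber has two rational components and Euler number $15$, and $\sigma/\lambda$ generates the relative canonical sheaf.
\end{lemma}

\begin{proof}
Let $S$ be the K3 fiber. By Lemma~\ref{lem:pencil}(1), $\tau'$ acts on its $2$-form by $-1$. So the fixed locus $\Phi$ is a smooth curve. Its Euler number is $2+11-11=2$ by the Lefschetz formula. The quotient $\pi\colon S\to S'$ is a smooth rational surface of Picard number $11$, and $\pi^*\Pic S'$ has discriminant $2^{11}$. By Proposition~\ref{prop:lattice}(4), it has odd index in $(\Pic S)^{\tau'}$, and so equals it.

A component $\Phi_1$ of $\Phi$ is therefore the zero divisor of an eigensection of a line bundle pulled back from $S'$. An invariant section has even order along $\Phi_1$, and an anti-invariant one vanishes on all of $\Phi$. Thus $\Phi=\Phi_1\simeq\mathbb P^1$.

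Along $\Phi$ the action on $\cY$ has eigenvalues $(1,-1,-1)$, and it preserves $d\lambda\wedge\sigma=dt\wedge\sigma/2\lambda$. The new fiber is the union of $S'$ and a ruled surface over $\Phi$, meeting in a copy of $\Phi$. Its Euler number is $13+4-2$.
\end{proof}

\section{The fiber with monodromy of order $n$}

Let $0\in P$ be a fixed point of $g$. Write $g^*\lambda=\xi\lambda$ and $t=\lambda^n$. By Lemma~\ref{lem:pencil}(1), $g^*\sigma=\xi\sigma$.

\begin{proposition}\label{prop:g}
The quotient by $g$ of the generic fiber of $\cY$ has a regular projective model $X'$ over $k[t]_{(t)}$ on which $h$ is ample and $\sigma/\lambda$ generates the relative canonical sheaf. Its special fiber is obtained from a smooth rational surface with $K^2=-d$ by contracting a cuspidal anticanonical curve.
\end{proposition}

We build $X'$ from a Weierstrass equation, and then show that $h$ is ample on it.

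\subsection{Choice of an elliptic fibration}
The lattice $I=N_0^g$ is even, of signature $(1,8+d)$ and discriminant $d$. By \cite{Ni},
\[
I\simeq U\oplus E_8\oplus A,\qquad A=A_{d-1},
\]
where $U$ is the hyperbolic plane and root lattices are now negative definite. The sublattice $N\subset N_0$ is defined by $y\cdot v\equiv0\pmod p$ for a nonzero isotropic vector $v\in I/pI$.

Call $\beta\in I$ \emph{special} if $\beta^2=-d(d-1)$ and $\beta/d\in I^*$. Reflections in special vectors preserve $I$, and their mirrors cut the positive cone into chambers. If a special vector were orthogonal to $M$, then $\beta/d$ would be the projection of a vector of $N_0\cap M^\perp=N\cap M^\perp$. Proposition~\ref{prop:lattice}(3) excludes this. Hence $h$ lies in an open chamber $\cC$.

\begin{lemma}\label{lem:decomp}
The decomposition of $I$ can be chosen so that the positive cone of $U\oplus E_8$ lies in $\overline\cC$, $v\in E_8/pE_8$, and $v\cdot\alpha\ne0$ for all roots $\alpha\in E_8$.
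\end{lemma}

\begin{proof}
The reflections are transitive on chambers, so the first condition can be met. Put $E=U\oplus E_8$. Since $I^*/I$ is cyclic of order $d$, no two special vectors are orthogonal, and for $d=2$ their products are even. So the special vectors orthogonal to a given positive vector span a space of dimension at most $d-1$. Hence only the mirrors of special vectors of $A$ meet the positive cone of $E$, and $\mathrm O^+(E)$ preserves $\cC$.

By strong approximation, $\mathrm O^+(E)$ is transitive on the nonzero vectors of $E/pE$ of a given square. The $E$-component of $v$ is nonzero, because $A/pA$ is anisotropic. So for a primitive isotropic $e\in E$ we may give $v\cdot e$ any value.

The special vectors orthogonal to $e$ are the $\beta+dje$ with $\beta\in A$ special and $j\in\Z$. Their mirrors form an affine arrangement of type $A_{d-1}$, in which $\cC$ determines an alcove. Each vertex of the alcove gives a decomposition satisfying the first condition. Moving along an edge $\varpi\in A$ replaces $y\in A$ by $y+(y\cdot\varpi)e$, and so changes the $A$-component of $v$ by $(v\cdot e)\varpi$. Any $d-1$ consecutive edges span $A/pA$. After $d-1$ such moves we therefore reach $v\in E/pE$.

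Finally, use $\mathrm O^+(E)$ to move $v$ to the isotropic vector
\[
(0,1,2,3,4,5,7,31)\quad(p=71),\qquad(0,1,2,3,4,5,6,40)\quad(p=89)
\]
in the usual coordinates of $E_8$. Modulo $p$ the coordinates are distinct up to sign, and no signed sum of all eight vanishes.
\end{proof}

Let $e,s$ be a basis of $U$ with $e^2=0$, $e\cdot s=1$, $s^2=-2$ and $H=3e+s\in\overline\cC$. Apply Theorem~\ref{thm:ogus} near $0$ to a general class $h_1\in\cC$ close to $H$. We obtain a family $\cY'$ with an action of $g$. On it $H$ is nef, and $e$ defines an elliptic fibration with section $s$. The fiber $S=\cY'_0$ has a singular fiber of type $\mathrm{II}^*$, which we place at $u=0$ in coordinates $(u:z)$.

Diagonalize the action of $g$ on the Weierstrass equation of $S$. In the chart $z=1$ the monomials $y^2,x^3,u^5$ occur, so $g$ acts on $(u,x,y)$ by $(\xi^6,\xi^{10},\xi^{15})$. Only one further monomial has the same character. Hence $S$ has the equation
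\[
y^2=x^3+u^5z^7+u^{12-d}z^d .
\]
The fiber at $z=0$ has type $\mathrm{IV}$ for $d=2$ and type $\mathrm I_0^*$ for $d=3$. Its non-identity components are orthogonal to $v$, so they extend over the family. The special vectors of $A$ are sums of $g$-orbits of roots supported in this fiber.

\subsection{The rescaled equation}
Over $k[\lambda]_{(\lambda)}$ choose an equivariant Weierstrass equation $y^2=f(x,u,z)$ for $\cY'$ which reduces to the one above. We arrange that $f$ has multiplicity $d$ along the section $x=z=0$.

Consider the $E_8$-point $u=x=y=0$, which $\cY'$ resolves simultaneously. We use the following theorem of Artin and Shepherd-Barron \cite[\S2]{SB}. Simultaneous resolutions of a rational double point are represented by a smooth germ, which is a Galois cover of the versal base with group the Weyl group. The fixed locus of the reflection in a positive root $\alpha$ is the smooth divisor along which $\alpha$ remains effective.

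By Lemmas~\ref{lem:decomp} and~\ref{lem:pencil}(1), our curve is transverse to all $120$ of these divisors. So the discriminant vanishes to order $240$ in $\lambda$. In other words, the orders of the eight critical values of $f(x,u,1)$ near the origin add up to $240$.

Substitute $(\lambda^6u,\lambda^{10}x,\lambda^{15}y)$ for $(u,x,y)$ and divide by $\lambda^{30}$. By equivariance the new coefficients are functions of $t$. They are regular at $t=0$, except possibly for a constant term of original order $6$ when $n=24$. The partial derivatives do not involve the constant term, so the eight critical points have integral coordinates after the substitution. A constant term of order $6$ would give total order $48$, so it does not occur. Total order $240$ now means that all rescaled critical values are units.

We have obtained a Weierstrass equation $y^2=f_0+tf_1$ over $k[t]_{(t)}$, with $2$-form $\sigma/\lambda$ up to a unit. Here
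\[
f_0=x^3+z^3b_1x^2+z^5b_3x+z^7b_5,
\]
where $b_i$ is a form of degree $i$ and $b_5(1,0)\ne0$. The polynomial $f_1$ lies in $(x,z)^d$, and its coefficient of $u^{12-d}z^d$ is a unit. The part $\Sigma^\circ$ of the special fiber in the affine chart $z=1$ is smooth. Replacing $(x,y)$ by $(z^2x,z^3y)$ completes $\Sigma^\circ$ to a rational elliptic surface $\Sigma$. All its fibers are irreducible, and the fiber at $z=0$ is cuspidal. Thus $\Pic\Sigma^\circ\simeq E_8$.

In the base of the double cover, blow up the section $x=z=0$. For $d=3$ the exceptional divisor joins the branch locus, and we also blow up its intersection with the other branch component. This intersection is regular, as it is given by $x^3+t\cdot\text{unit}=0$. Let $X'$ be the resulting double cover. Both blow-ups are crepant. The special fiber $X'_0$ is irreducible and has one singular point, near which $X'$ has the equation
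\[
\begin{aligned}
y^2&=zx^3+z^3b_1x^2+z^4b_3x+z^5b_5+t\cdot\text{unit}&&(d=2),\\
zy^2&=x^3+z^2b_1x^2+z^3b_3x+z^4b_5+t\cdot\text{unit}&&(d=3).
\end{aligned}
\]
So $X'$ is regular. One blow-up of the singular point, in which $y$ has weight two when $d=2$, gives a resolution $\widetilde\Sigma\to X'_0$. The exceptional curve $D$ is cuspidal and anticanonical, with $D^2=-d$. The surface $\widetilde\Sigma$ dominates $\Sigma$, and $D$ maps isomorphically onto the fiber $z=0$.

\subsection{Ampleness of $h$}
By Tsen's theorem the classes in $N^g$ descend to the generic fiber of $X'$. They extend uniquely to $X'$. Restriction gives an isometric embedding of $N^g$ in $D^\perp\subset\Pic\widetilde\Sigma$. Since $D^\perp$ has rank $9+d$ and discriminant $d$, the index is $p$.

We claim that this embedding extends to an isometry $I\simeq D^\perp$. Write $N^g=U\oplus A\oplus E_v$, where $E_v=E_8\cap N$. Classes in $U\oplus A$ are supported on the section and over $z=0$. So $D^\perp=U\oplus A\oplus E'$, where $E'\subset\Pic\Sigma$ maps isomorphically to $\Pic\Sigma^\circ$. It suffices to extend $E_v\to\Pic\Sigma^\circ$ to $E_8$.

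Let $\cO_1$ be the completed local ring of the original Weierstrass family at the $E_8$-point. Let $\cO_2$ be the $\lambda$-adic completion of the rescaled affine chart, taken over $k[\lambda]_{(\lambda)}$. The substitution defines a homomorphism $\cO_1\to\cO_2$. Restriction to $\Sigma^\circ$ therefore factors through
\[
\Pic\cO_1[1/\lambda]\longrightarrow\Pic\cO_2[1/\lambda]=\Pic\cO_2\longrightarrow\Pic\Sigma^\circ .
\]
The small resolution $\cY'$ identifies the first group with $\operatorname{Hom}(E_8,\Z)=E_8$. This proves the claim.

The kernel of $D^\perp\to\Pic D$ contains $N^g$. It does not contain $E'$, because $\Sigma$ has a section disjoint from the zero section. So the kernel is $N^g$.

Choose an ample class $h'=jH-\Theta$ on $X'$, with $\Theta$ exceptional and $j\gg0$. It has the same signs as $h_1$ on the special vectors of $A$, so $h'\in\cC$. Let $\Xi\ne D$ be an irreducible curve on $\widetilde\Sigma$. Its projection $\overline\Xi$ to $D^\perp\otimes\Q$ satisfies
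\[
\overline\Xi{}^2=\Xi^2+(\Xi\cdot D)^2/d,\qquad \Xi^2\ge\Xi\cdot D-2 .
\]
If $\overline\Xi{}^2\ge0$, then $\Xi$ is positive on the whole positive cone. Otherwise $\Xi$ is a $(-1)$-curve with $\Xi\cdot D=1$, or a $(-2)$-curve disjoint from $D$. In the first case $d\overline\Xi$ is special, so $\Xi$ is positive on all of $\cC$. In the second case $\Xi$ is a root of $N^g$, so $h\cdot\Xi\ne0$.

If $h\cdot\Xi<0$, the mirror of $\Xi$ separates $h$ from $h'$. It therefore meets $\cC$, and the reflection in $\Xi$ preserves $\cC$. This reflection lowers the positive integer $h\cdot h'$. After finitely many such reflections $h$ becomes ample on $X'$, by Nakai's criterion.

The reflections commute with $g$ and are trivial on $V$. So we may absorb them into the marking of $\cY'$ without changing its periods. Then $h$ is ample on the generic fibers of both $\cY$ and $\cY'$. By Theorem~\ref{thm:ogus} these fibers are $g$-equivariantly isomorphic. This proves Proposition~\ref{prop:g}.\qed

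\section{The Calabi--Yau threefold}

The map $P/\langle g\rangle\to B$ is \'etale at the image of $0$, with trivial residue extension. So the polarized model $(X',h)$ descends to the local ring of $B$, by intersecting its section ring with that of the generic fiber of $Z/G$. Insert this model into $Z/G$, and blow up the curve of Lemma~\ref{lem:tauprime}. We obtain a smooth threefold with a fibration $\varphi\colon X\to B$. A large multiple of $h$, minus the exceptional divisor, is relatively ample. Thus $X$ is projective.

The rational map $\cY\dashrightarrow X$ has degree $2n$, which is prime to $p$. By principalization \cite{Cu}, it becomes a morphism $\pi\colon\widetilde\cY\to X$ after a sequence of blow-ups with smooth centers.

\begin{proposition}\label{prop:cy}
The threefold $X$ is Calabi--Yau, with $b_3(X)=0$ and $b_2(X)=d+5$. It has no smooth proper lifting to characteristic zero.
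\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:tau} and~\ref{lem:tauprime} and Proposition~\ref{prop:g}, $\omega_{X/B}=\varphi^*\mathcal L$ for a line bundle $\mathcal L$. The pullback of $\mathcal L$ to $P$ is $\omega$ twisted by the $n$ points over the second branch point and the two points over the third. Hence
\[
2n\deg\mathcal L=(p-1)+n+2=4n,
\]
and $\omega_X\simeq\cO_X$. The trace splits $\cO_X\to\pi_*\cO_{\widetilde\cY}$, so $H^1(\cO_X)=0$ by Lemma~\ref{lem:pencil}. Serre duality gives $H^2(\cO_X)=0$.

Choose a finite field of definition. Let $X^\circ$ be the complement of the three singular fibers. It is a finite quotient of $\cY|_{P^\circ}$ for an open $P^\circ\subset P$. So $H^3_c(X^\circ)$ embeds in $H^1_c(P^\circ)\otimes N(-1)$, which has weight two. The components of the singular fibers are birational to K3 or rational surfaces, so the third cohomology of these fibers has no part of weight three. As $H^3(X)$ is pure of weight three, it vanishes.

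By tameness $e(X^\circ)=-24$. The three fibers have Euler numbers $24-a$, $15$ and $11+d$. Hence $2+2b_2(X)=26+d-a$, which gives $b_2(X)=d+5$.

The generic fiber of a lifting to characteristic zero would have $h^3(\cO)=1$, by semicontinuity and the invariance of $\chi(\cO)$. It would therefore have $b_3\ge2$, contrary to smooth proper base change.
\end{proof}

\section{Crystalline cohomology and deformation consequences}

Once torsion is excluded, the remaining assertions follow by the arguments of \cite[Section~7]{BCCO}.

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Points and smooth curves have torsion-free crystalline cohomology. By Lemma~\ref{lem:pencil} and the blow-up formula \cite{Gr}, so does $\widetilde\cY$. Since $\pi_*\pi^*=2n$ is invertible in $W(k)$, so does $X$. The rank of $H^3_{\mathrm{cris}}(X)$ is $b_3(X)=0$ by \cite{KM}. Hence $H^3_{\mathrm{dR}}(X/k)=0$.

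As $H^0(\Omega^3_X)\ne0$, the Hodge--de Rham spectral sequence does not degenerate. By Deligne--Illusie \cite{DI}, $X$ does not lift to $W_2(k)$. Frobenius on $H^3(\cO_X)$ factors through $H^3_{\mathrm{dR}}$, so it is zero.

The map $\pi$ is separable, so $H^0(\Omega^2_X)=0$ by Lemma~\ref{lem:pencil}. In the conjugate spectral sequence, $H^1(\Omega^2)$ receives no differential. Its only possible target is $H^3(\Omega^1)$, which is dual to $H^0(\Omega^2)$. So it survives to $H^3_{\mathrm{dR}}=0$, and $H^1(T_X)\simeq H^1(\Omega^2_X)=0$. The versal deformation ring is therefore a quotient of $W(k)$. It has no $W_2(k)$-point, so it equals $k$.
\end{proof}

\end{document}
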